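\documentclass[11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{definition}{Definition}[section]
\newcommand{\R}{\mathbb R}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathcal N}
\newcommand{\T}{\mathcal T}
\newcommand{\C}{\mathcal C}

\begin{document}

\title{Automorphic trilinear forms on hyperbolic manifolds\\ and totally geodesic hypersurfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
On a compact hyperbolic $n$-manifold, the triple products of two fixed eigenfunctions with a varying third one are governed, for $n\geq 5$, by the totally geodesic hypersurfaces. For standard congruence manifolds we prove an asymptotic formula for their mean square, whose constant is a sum over these hypersurfaces. The optimal growth exponent valid for all compact hyperbolic $n$-manifolds is determined for every $n\geq3$. The analogue of the Lindel\"of conjecture of Bernstein and Reznikov is false for $n\geq5$.
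\end{abstract}

\noindent 2020 Mathematics Subject Classification: 11F70, 22E45, 42B37.\\
Key words: trilinear form, triple product, totally geodesic hypersurface, decoupling.

\section*{Introduction}

The invariant trilinear forms on the spherical principal series of $G=SO_0(1,n)$ were constructed by Clerc and \O rsted \cite{co} and classified by Clerc \cite{c1,c2}. The use of such forms to estimate automorphic integrals goes back to Bernstein and Reznikov \cite{br2}, and leads to the following problem.

Let $M=\Gamma\backslash\mathbb H^n$ be a compact hyperbolic manifold, with $\Gamma\subset G$, and put $\rho=\frac{n-1}2$. Let $(\varphi_j)$ be an orthonormal basis of real Laplace eigenfunctions, with eigenvalues $\rho^2+t_j^2$. Fix two nonconstant real eigenfunctions $\varphi,\varphi'$, with eigenvalues $\rho^2-\lambda^2$ and $\rho^2-\lambda'^2$, and set
\[c_j=\int_M\varphi\,\varphi'\varphi_j\ ,\qquad \N(T)=\sum_{1\leq t_j\leq T}c_j^2\,e^{\pi t_j}\ .\]
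Integration over $\Gamma\backslash G$ is an invariant trilinear form on the representations generated by $\varphi,\varphi',\varphi_j$. For $t_j$ large, the multiplicity one theorem shows that it is a multiple $\alpha_j\mathcal K^{(\lambda,\lambda',it_j)}$ of the model form of \cite{c1}. When $\lambda,\lambda'$ are imaginary, the Bernstein--Reznikov integral \cite[\S2.2]{c1} and Stirling's formula give
\[|\alpha_j|^2\asymp t_j^{4-n}e^{\pi t_j}c_j^2\ .\]
The problem is to find the size of $\alpha_j$. For surfaces, the $\alpha_j$ are bounded in mean square \cite{br2}, and it is conjectured in \cite{br3} that $\alpha_j\ll t_j^\eta$ for every $\eta>0$. Subconvex bounds for surfaces are proved in \cite{br3} and, for holomorphic forms, in \cite{abk}. For $n\geq3$, by Weyl's law, boundedness in mean square amounts to $\N(T)\ll T^{2n-4}$.

We show that the truth is different from dimension $5$ on. By a \emph{hypersurface} of $M$ we mean a closed, immersed, co-oriented, totally geodesic hypersurface $Z$. Denote its volume by $|Z|$ and the mean value over it by $\langle\cdot\rangle_Z$. With $\partial_\perp$ the normal derivative, let
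\begin{equation}\label{AZ}
A_Z(\varphi)=\sqrt\pi\,\Gamma(\rho-\tfrac12)\left(\frac{\langle\varphi\rangle_Z}{\Gamma(\frac{\rho+\lambda}2)\Gamma(\frac{\rho-\lambda}2)}+\frac{i\,\langle\partial_\perp\varphi\rangle_Z}{2\,\Gamma(\frac{\rho+1+\lambda}2)\Gamma(\frac{\rho+1-\lambda}2)}\right).
\end{equation}
Call $M$ a \emph{standard congruence manifold} if $\Gamma$ is a congruence subgroup of $SO(q,\mathcal O_\Bbbk)\cap G$, where $\Bbbk\neq\mathbb Q$ is a totally real field and $q$ is a quadratic form over $\Bbbk$, Lorentzian at one place and definite at the others. Such manifolds exist in every dimension and contain infinitely many hypersurfaces.

\begin{theorem}\label{asym}
Let $n\geq5$. The series
\[\mathfrak S=\sum_Z|Z|\,|A_Z(\varphi)|^2|A_Z(\varphi')|^2\ ,\]
taken over all hypersurfaces of $M$, converges.

$i)$ If $M$ is a standard congruence manifold, then
\[\N(T)=\big(C_n\mathfrak S+o(1)\big)\,T^{3n-8}\ ,\]
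where $C_n>0$ depends only on $n$.

$ii)$ If $M$ is arithmetic and has no hypersurface, then $\N(T)\ll T^{3n-8-\delta}$ for some $\delta>0$.
\end{theorem}

The next result does not require arithmeticity. Put
\[m=\max(2n-4,\,3n-8)\ .\]

\begin{theorem}\label{order}
Let $n\geq3$. For every compact $M$ and every $\eta>0$, $\N(T)\ll T^{m+\eta}$. Suppose that $\varphi'=\varphi$, and that either $n\leq4$ or $A_Z(\varphi)\neq0$ for some hypersurface $Z$. Then $\N(T)=T^{m+o(1)}$.
\end{theorem}

The volume measure of a hypersurface $Z$ is not a smooth density on $M$, so infinitely many eigenfunctions have $A_Z(\varphi)\neq0$. For these, a bound $|\alpha_j|^2\ll t_j^{\theta}$ forces $\theta\geq n-4$. Thus the analogue of the Bernstein--Reznikov conjecture fails for every $n\geq5$, even on average.

The exponential rate $e^{\pi t_j}$ was found by Sarnak \cite{sa} in low dimensions by analytic continuation, a method developed in \cite{br1,ks}. Kr\"otz and Stanton \cite{ks} state the bound $\N(T)\ll T^{2n-4}$ for $\varphi'=\varphi$ and all $n\geq3$. Theorem \ref{order} contradicts this statement for $n\geq5$. The contradiction is elementary (see 4.3), and we do not use that statement in any dimension.

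The main analytic tool concerns all vectors of an automorphic representation. Let $S=S^{n-1}$, and let $\nu:\C^\infty(S)\to\C^\infty(\Gamma\backslash G)$ be the realization of the principal series $\pi_\lambda$ attached to $\varphi$, with $\Re\lambda\leq0$. The $L^2$ norm of $\nu(v)$ is equivalent to the Sobolev norm of $v$ of order $-\Re\lambda$. Put
\[p_c=\frac{2n}{n-2}\ ,\qquad \sigma(p)=\max\Big(0,\ \frac{n-2}2-\frac np\Big)\ .\]

\begin{theorem}\label{Lp}
Let $n\geq3$, $2\leq p\leq4n-6$ and $s>\sigma(p)$. Then
\[\|\nu(v)\|_{L^p(\Gamma\backslash G)}\ll\|v\|_{H^{s-\Re\lambda}(S)}\ ,\qquad v\in\C^\infty(S)\ .\]
If $p>p_c$ and $A_Z(\varphi)\neq0$ for some $Z$, the inequality fails for $s<\sigma(p)$.
\end{theorem}

For surfaces, Bernstein and Reznikov \cite{br3} bounded the $L^4$ norms of the $K$-types, and asked which norm $L^4$ induces on the representation. The threshold $n=5$ above comes from the equivalence $p_c<4\Longleftrightarrow n\geq5$.

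Theorem \ref{Lp} is deduced from the decoupling theorem of Guo, Oh, Zhang and Zorin-Kranich \cite{gozz}, which extends that of Bourgain and Demeter \cite{bd}. The iteration is modelled on \cite{ps,bhs}, with the action of $G$ supplying the rescaling. The proof of Theorem \ref{asym} then follows the pattern of the circle method: tubes around hypersurfaces are the major arcs, and $\mathfrak S$ is the singular series. The estimate on the minor arcs uses thickening as in \cite{v}, and a closing argument of the kind used for effective equidistribution in \cite{emv,lmw}. That periods over totally geodesic submanifolds can defeat a Lindel\"of-type bound was discovered, for sup norms, by Rudnick and Sarnak \cite{rs}.

\medskip
\centerline{\bf Summary}
\medskip

{\bf 1. Notation}

{\bf 2. The $L^p$ estimate}

\hskip1cm 2.1 A decoupling inequality

\hskip1cm 2.2 Horospherical averages

\hskip1cm 2.3 The Sobolev inequality

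{\bf 3. Analytic continuation}

\hskip1cm 3.1 Vectors concentrated along the equator

\hskip1cm 3.2 The spectral identity

{\bf 4. Totally geodesic hypersurfaces}

\hskip1cm 4.1 Periods

\hskip1cm 4.2 Separation and the singular series

\hskip1cm 4.3 Lower bounds

{\bf 5. The asymptotic formula}

\hskip1cm 5.1 Away from the hypersurfaces

\hskip1cm 5.2 Near the hypersurfaces

\hskip1cm 5.3 End of the proof

\hskip1cm 5.4 Final remarks

\section{Notation}

Throughout, $n\geq3$ and $d=n-1=2\rho$. The space $\R^{1,n}$ has basis $e_0,\dots,e_n$ and form $[x,y]=-x_0y_0+x_1y_1+\dots+x_ny_n$. Let $K$ and $H$ be the stabilizers in $G$ of $e_0$ and $e_1$, and let $K_H=K\cap H$, with its Haar probability measure. Then $\mathbb H^n=Ge_0$. The group $H$ preserves the \emph{equator} $\{x_1=0\}$ of $S$. Let $a_s$ be the boost of length $s$ in the plane $(e_0,e_1)$. Let $b_R\in H$ be the boost of length $\log R$ in the plane $(e_0,e_2)$, with attracting point $e_2\in S$.

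With $\kappa$ the conformal factor, the principal series is
\[\pi_\lambda(g)v(x)=\kappa(g^{-1},x)^{\rho+\lambda}\,v(g^{-1}x)\ .\]
Let $X=\Gamma\backslash G$, with the Haar measure which projects to the volume of $M$. Choose $\lambda\in i\R\cup(-\rho,0)$. There is a unique continuous $G$-map $\nu:(\pi_\lambda,\C^\infty(S))\to\C^\infty(X)$ with $\nu(1)=\varphi$. We write $\pi=\pi_\lambda$, and a prime denotes the objects attached to $\varphi'$.

Every $\gamma\neq1$ in $\Gamma$ is loxodromic. So the subspace of $\R^{1,n}$ fixed by $\gamma$ is positive definite. Translation lengths in $\Gamma$ are bounded below.

Hypersurfaces of $M$ correspond to closed $H$-orbits $Z=\Gamma gH\subset X$, hence to the orbits $\Gamma y$, $y=ge_1$, for which the stabilizer $\Gamma_y$ acts cocompactly on the hyperplane $\Pi_y=y^\perp\cap\mathbb H^n$. The orbit $Z$ carries the $H$-invariant measure $dz$ of mass $|Z|\gg1$. For $\xi=(\xi_0,\xi')\in e_1^\perp\simeq\R^{1,d}$, define $\xi^\sharp\in\mathfrak g$ by
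\[\xi^\sharp x=[x,e_1]\,\xi-[x,\xi]\,e_1\ .\]
These elements form a complement to $\mathfrak h$, and $\mathrm{Ad}(h)\xi^\sharp=(h\xi)^\sharp$ for $h\in H$. The \emph{tube} of radius $r$ about $Z$ is
\[\T(Z,r)=\{z\exp\xi^\sharp:\ z\in Z,\ |\xi|<r\}\ .\]
In these coordinates the measure of $X$ is $\mu_n(1+O(|\xi|^2))\,dz\,d\xi$, with $\mu_n>0$.

The letter $\eta$ denotes an arbitrarily small positive number. Implied constants may depend on $\Gamma,\varphi,\varphi',p,\eta$, but never on $Z$.

\section{The $L^p$ estimate}

In this section $2\leq p\leq4n-6$ and $\sigma=\sigma(p)$. The \emph{spectrum} of a tempered function is the support of its Fourier transform, normalized so that $e^{i\xi\cdot x}$ has spectrum $\{\xi\}$.

\subsection{A decoupling inequality}

Let $e$ be the first basis vector of $\R^d$, and define $Q:\R^d\to\R^d$ by
\[Q(x)=|x|^2e-2(e\cdot x)\,x\ .\]

\begin{proposition}\label{dec}
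There is $c=c(d)>0$ with the following property. Let $\delta<1$ be dyadic. For each dyadic cube $\square\subset[0,1]^d$ of side $\delta$, let $F_\square\in L^p(\R^{2d})$ have its spectrum within distance $c\delta^2$ of $\{(x,Q(x)):x\in\square\}$. Then
\[\Big\|\sum_\square F_\square\Big\|_p\leq C_\eta\,\delta^{-\sigma-\eta}\Big(\sum_\square\|F_\square\|_p^2\Big)^{1/2},\]
where $C_\eta$ depends only on $d,p,\eta$.
\end{proposition}

\begin{proof}
By \cite[Theorem 1.1]{gozz}, the inequality holds with $\sigma$ replaced by
\[\max_{0\leq d',n'\leq d}\Big((d'-\mathfrak d_{d',n'})\big(\tfrac12-\tfrac1p\big)-\tfrac2p(d-n')\Big)\ .\]
Here $\mathfrak d_{d',n'}$ is the least number of variables on which $B'\circ Q\circ B$ depends, as $B,B'$ run over the $d\times d$ matrices of ranks $d',n'$. For an extremal pair, $B'\circ Q$ vanishes on a subspace $E$ of dimension at least $d'-\mathfrak d_{d',n'}$, and the span of $Q(E)$ has dimension at most $d-n'$. So it suffices to show that, for every subspace $E\neq0$,
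\begin{equation}\label{subsp}
\big(\tfrac12-\tfrac1p\big)\dim E-\tfrac2p\dim\mathrm{span}\,Q(E)\leq\sigma\ .
\end{equation}
If $E\subset e^\perp$, the span is $\R e$, and the left side is at most $\frac{d-1}2-\frac{d+1}p\leq\sigma$. Otherwise pick $x\in E$ with $e\cdot x\neq0$. As $y\cdot dQ(x)y=-2(e\cdot x)|y|^2$, the map $dQ(x)$ is injective. It sends $E$ into the span of $Q(E)$. The left side of \eqref{subsp} is then at most $\max(0,\frac d2-\frac{3d}p)$, which is at most $\sigma$ because $p\leq4d-2$.
\end{proof}

\subsection{Horospherical averages}

We use the noncompact picture, in which $\mathcal S(\R^d)$ embeds continuously in $\C^\infty(S)$ and $\mathfrak g$ is the space of conformal vector fields on $\R^d$. A constant field $V$ exponentiates to the translation $n_V$, and $\pi(n_V)u=u(\cdot-V)$. Write $\|v\|_\nu=\|\nu(v)\|_{L^p(X)}$. This is a continuous $G$-invariant norm on $\C^\infty(S)$.

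\begin{lemma}\label{dyson}
Let $u\in\C^\infty(S)$. There is a polynomial map $P$ from $\R^d\times\mathfrak g$ to a finite-dimensional subspace of $U(\mathfrak g)$ such that
\[\big\|\pi(\exp(V+W))u-d\pi(P(V,W))\,\pi(n_V)u\big\|_\nu\ll(1+|V|)^{2d}|W|^d\ .\]
\end{lemma}

\begin{proof}
Omit $\pi$ from the notation. Iterating Duhamel's formula $d$ times gives
\[e^{V+W}u=\sum_{j<d}\int e^{s_0V}We^{s_1V}\cdots We^{s_jV}u\,ds+\int e^{s_0(V+W)}We^{s_1V}\cdots We^{s_dV}u\,ds\ ,\]
the integrals being over the simplices $s_i\geq0$, $\sum s_i=1$. The element $\mathrm{Ad}(e^{sV})W$ is linear in $W$ and of degree at most $2$ in $sV$. In the first sum, move all exponentials to the right; this defines $P$. In the last term, move them to the left and use the invariance of the norm.
\end{proof}

\begin{proposition}\label{horo}
Let $u\in\mathcal S(\R^d)$ have compact spectrum not containing $0$. If $f\in L^2(\R^d)$ is supported in a ball of radius $T\geq1$, then
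\[\|f*u\|_\nu\ll_u T^{\sigma+2\eta}\|f\|_2\ .\]
\end{proposition}

\begin{proof}
{\bf Step 1.} Fix a dyadic $\delta$ with $C_\eta\leq\delta^{-\eta}$. Define $\hat u(\xi)=\int u(z)e^{iz\cdot\xi}dz$, so that $u(\cdot-V)$, as a function of $V$, has spectrum in $\mathrm{Supp}\,\hat u$. By a finite partition of unity, we may assume that $\hat u$ is supported in $|\xi-\xi^*|\leq c'\delta^2|\xi^*|$, where $\xi^*\neq0$ and $c'$ is small in terms of $c$ and $d$. Choose coordinates such that $\xi^*=|\xi^*|e$.

Let $\mathcal D(T)$ be the best constant in $\|f*u\|_\nu\leq\mathcal D(T)\|f\|_2$ for $f$ supported in a cube of side $T$. By invariance it does not depend on the position of the cube, and it is bounded for $T\leq1$. It suffices to prove that
\begin{equation}\label{rec}
\mathcal D(T)\leq\delta^{-\sigma-2\eta}\,\mathcal D(\delta T)+O_{u,\delta}(1)\qquad(T\geq1)\ ,
\end{equation}
since iteration then gives the result. Let $f$ be supported in $[0,T]^d$, and let $f_\square$ be its restriction to $T\square$.

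{\bf Step 2.} For $\zeta=(\zeta',\zeta'')\in\R^{2d}$, consider the conformal vector field
\[V_\zeta(x)=|\xi^*|^{-1}\big((\zeta'\cdot e)x+(\zeta'\cdot x)e-(e\cdot x)\zeta'+|x|^2\zeta''-2(\zeta''\cdot x)x\big)\ .\]
It satisfies
\begin{equation}\label{phase}
\xi^*\cdot V_\zeta(x)=\zeta'\cdot x+\zeta''\cdot Q(x)\ .
\end{equation}
Let $g_\zeta\in G$ be the exponential of the field $y\mapsto V_\zeta(y/T)$. For $y\in[0,T]^d$ we have $g_\zeta n_y=n_y\exp(V+W)$, where $V=V_\zeta(y/T)$ is a constant field and $W$ is the field $z\mapsto V_\zeta((y+z)/T)-V_\zeta(y/T)$. Both are linear in $\zeta$, with $|V|\ll|\zeta|$ and $|W|\ll|\zeta|/T$. Put
\[F_\square(\zeta)=\int f_\square(y)\,\nu\big(\pi(n_y)\,d\pi(P(V,W))\,\pi(n_V)u\big)\,dy\ \in\ \C^\infty(X)\ .\]
As $\|f_\square\|_1\leq T^{d/2}\|f_\square\|_2$, Lemma \ref{dyson} gives
\begin{equation}\label{err}
\big\|\nu(\pi(g_\zeta)(f_\square*u))-F_\square(\zeta)\big\|_{L^p(X)}\ll(1+|\zeta|)^{3d}\|f_\square\|_2\ .
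\end{equation}

{\bf Step 3.} Fix a point of $X$ and fix $y$. The integrand defining $F_\square$ is a finite sum of terms of the form (polynomial in $\zeta$) $\times\ \ell(u(\cdot-V_\zeta(y/T)))$, with $\ell$ a tempered distribution. Its spectrum in $\zeta$ therefore consists of linear forms $\zeta\mapsto\xi\cdot V_\zeta(y/T)$ with $\xi\in\mathrm{Supp}\,\hat u$. By \eqref{phase}, the spectrum of $F_\square$ lies within $c\delta^2/2$ of the graph of $Q$ over $\square$.

Choose $\vartheta\in\mathcal S(\R^{2d})$ with $\|\vartheta\|_p=1$ and spectrum in the ball of radius $c\delta^2/2$. Apply Proposition \ref{dec} to the functions $\vartheta F_\square$ at each point of $X$. Minkowski's inequality ($p\geq2$) yields the same inequality in $L^p(\R^{2d}\times X)$. By invariance, the function $\vartheta(\zeta)\,\nu(\pi(g_\zeta)v)$ has norm $\|v\|_\nu$ in this space, for every $v$. Using \eqref{err} on both sides, we get
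\[\|f*u\|_\nu\leq\delta^{-\sigma-2\eta}\Big(\sum_\square\|f_\square*u\|_\nu^2\Big)^{1/2}+O_{u,\delta}(\|f\|_2)\ .\]
This proves \eqref{rec}.
\end{proof}

\subsection{The Sobolev inequality}

We prove the inequality in Theorem \ref{Lp}; its sharpness is proved in 4.3. Put $r=s-\Re\lambda>0$. By a partition of unity and rotations, we may assume that $v$ is supported in the unit ball of $\R^d$.

Take $\chi\in\C_c^\infty(\R^d)$ such that $\hat\chi$ vanishes at $0$ to order at least $r$ and has no zero on $\frac12\leq|\xi|\leq2$. Take $\hat\psi$ smooth and supported in this annulus, with $\sum_{j\in\mathbb Z}\hat\psi(2^{-j}\xi)=1$ for $\xi\neq0$. Define $u$ by $\hat u=\hat\psi/\hat\chi$. With $\chi_j=2^{jd}\chi(2^j\cdot)$ and $f_j(y)=(v*\chi_j)(2^{-j}y)$, we have in $\mathcal S(\R^d)$
\[v=v_\flat+\sum_{j\geq0}(f_j*u)(2^j\,\cdot)\ .\]
The Schwartz seminorms of the low frequency part $v_\flat$ are $O(\|v\|_2)$. The function $f_j$ is supported in a ball of radius $O(2^j)$, and $\|f_j\|_2\ll2^{j(\rho-r)}\|v\|_{H^r}$. The map $w\mapsto2^{j(\rho+\lambda)}w(2^j\cdot)$ is the action of an element of $G$. By Proposition \ref{horo}, the $j$-th term has norm
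\[\ll2^{-j(\rho+\Re\lambda)}\,2^{j(\sigma+2\eta)}\,2^{j(\rho-r)}\|v\|_{H^r}=2^{j(\sigma+2\eta-s)}\|v\|_{H^r}\ .\]
For $\eta$ small these bounds are summable.\qed

\section{Analytic continuation}

\subsection{Vectors concentrated along the equator}

\begin{definition}
For $L\geq1$, write $v\in\C(L)$ if $v\in\C^\infty(S)$ is supported in $|x_1|\ll1/L$ and satisfies, for every $j\geq0$,
\[\|D_1\cdots D_jv\|_\infty\ll_jL^{1-\rho+\Re\lambda}\ ,\]
whenever each $D_i$ is a vector field from a fixed basis of $\mathfrak h$, or $L^{-1}$ times a vector field from a fixed basis of $\mathfrak g$.
\end{definition}

The notation refers to families for which the implied constants are uniform. The condition means that derivatives along the equator cost $O(1)$, and normal derivatives cost $O(L)$.

\begin{lemma}\label{class}
Let $v\in\C(L)$.

$i)$ $d\pi(W)v\in\C(L)$ for $W\in\mathfrak h$, and $L^{-1}d\pi(W)v\in\C(L)$ for $W\in\mathfrak g$.

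$ii)$ $\|v\|_{H^{s-\Re\lambda}}\ll L^{s-\frac{d-1}2}$ for $s\geq0$. Hence $\|\nu(v)\|_p\ll L^{\sigma(p)-\frac{d-1}2+\eta}$ for $2\leq p\leq4n-6$.

$iii)$ If $v$ is $K_H$-invariant and $1\leq R\leq L$, there is $u\in\C(L/R)$ such that
\[v=\int_{K_H}\pi(kb_R)\,u\,dk\ .\]
In particular (take $R=L$), $\|\nu(v)\|_\infty\ll1$.
\end{lemma}

\begin{proof}
Assertion $i)$ is immediate. The support of $v$ has measure $O(1/L)$, so $\|v\|_{H^r}\ll L^{r+\frac12-\rho+\Re\lambda}$ for integers $r\geq0$, and for real $r\geq0$ by interpolation. With Theorem \ref{Lp} this gives $ii)$.

For $iii)$, let $\chi_R(x)=\chi(R^2|x-e_2|^2)$, where $\chi\in\C_c^\infty(\R)$ is nonnegative and equal to $1$ on a large interval about $0$. On the support of $v$, the $K_H$-average $\overline\chi_R$ of $\chi_R$ is $\asymp R^{1-d}$, and its derivatives of order $j$ are $O(R^{1-d+j})$. The formula holds with $u=\pi(b_R^{-1})(\chi_Rv/\overline\chi_R)$. In stereographic coordinates centred at $e_2$, the equator is a hyperplane through $0$, and $\pi(b_R^{-1})w(z)=R^{-\rho-\lambda}w(z/R)$. Thus $u$ has size
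\[R^{-\rho-\Re\lambda}\,R^{d-1}\,L^{1-\rho+\Re\lambda}=(L/R)^{1-\rho+\Re\lambda}\ .\]
It is supported in a bounded set, within $O(R/L)$ of the equator. Its tangential derivatives cost $O(1)$ and its normal derivatives $O(L/R)$.
\end{proof}

The function $\pi(a_s)1=(\cosh s-x_1\sinh s)^{-\rho-\lambda}$ depends holomorphically on $s$ in the strip $|\Im s|<\frac\pi2$. For small $\eps>0$, its value at $s=i(\frac\pi2-\eps)$ is
\[v_\eps=(\sin\eps-ix_1\cos\eps)^{-\rho-\lambda}\ .\]
Take a dyadic partition of unity in $x_1$, whose last piece is supported in $|x_1|\ll\eps$. Since $|\sin\eps-ix_1\cos\eps|\asymp\eps+|x_1|$, this gives
\begin{equation}\label{dyad}
v_\eps=\sum_{L=2^j\leq1/\eps}L^{d-1}\,v_{\eps,L}\ ,
\end{equation}
where the $v_{\eps,L}\in\C(L)$ are $K_H$-invariant. Put $f_\eps=\eps^{d-1}\nu(v_\eps)$. By Lemma \ref{class},
\begin{equation}\label{fbounds}
\|f_\eps\|_\infty\ll1\ ,\qquad\|f_\eps\|_p\ll\eps^{\frac{d-1}2-\sigma(p)-\eta}\ ,\qquad\text{in particular}\quad\|f_\eps\|_{p_c}^{p_c}\ll\eps^{n-\eta}\ .
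\end{equation}

\subsection{The spectral identity}

The identity below is the one used in \cite{sa,br1,ks}. Let $\omega_t(r)$ be the spherical function of $\mathbb H^n$ with eigenvalue $\rho^2+t^2$, at distance $r$.

\begin{lemma}
\begin{equation}\label{spec}
I(\eps):=\eps^{-4(d-1)}\int_X|f_\eps f'_\eps|^2=\sum_jc_j^2\,\omega_{t_j}\big(i(\pi-2\eps)\big)\ ,
\end{equation}
and all terms of the sum are nonnegative.
\end{lemma}

\begin{proof}
The function $s\mapsto\nu(\pi(a_s)1)\,\nu'(\pi'(a_s)1)$ is holomorphic in the strip, with values in $L^2(X)$. For real $s$ it is the right translate of $\varphi\varphi'$ by $a_s$. The closed subrepresentations generated by the $\varphi_j$ are mutually orthogonal. For real $s$ the function lies in their closed sum, with components $c_j\varphi_j(\cdot\,a_s)$, and this persists in the strip. By analytic continuation of the matrix coefficient, $\varphi_j(\cdot\,a_s)$ has square norm $\omega_{t_j}(s-\bar s)$.
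\end{proof}

Let $B=B(\frac12,\rho)$ be the beta integral. Mehler's formula reads
\[\omega_t(i\beta)=\frac{2^\rho}{B}(\sin\beta)^{1-d}\int_0^\beta\cosh(ts)\,(\cos s-\cos\beta)^{\rho-1}ds\qquad(0<\beta<\pi)\ .\]
Put
\[\Psi(x)=\frac1B\int_1^\infty e^{-xu}(u^2-1)^{\rho-1}du\ ,\qquad\text{so that}\quad\Psi(x)\ll x^{1-d}e^{-x/2}\ .\]
Set $\beta=\pi-\delta$ and $s=\pi-\delta u$, and note that $\cos\delta-\cos\delta u\leq\delta^2(u^2-1)/2$. For $t\geq1$ and $\delta\leq1$ we obtain:

$\bullet$ $\omega_t(i(\pi-\delta))\ll e^{\pi t}\Psi(t\delta)$;

$\bullet$ $\omega_t(i(\pi-\delta))\gg e^{\pi t}$ if $t\delta\leq1$, by restricting to $1\leq u\leq2$;

$\bullet$ $\omega_t(i(\pi-\delta))\sim e^{\pi t}\Psi(t\delta)$ as $\delta\to0$, uniformly for $t\delta$ in a compact subset of $(0,\infty)$.

\noindent The finitely many $j$ with $t_j\notin[1,\infty)$ contribute $O(\eps^{1-d})$ to \eqref{spec}. Hence
\begin{equation}\label{sandwich}
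\N\Big(\frac1{2\eps}\Big)\ll I(\eps)\ll\eps^{1-d}+\int\Psi(2\eps t)\,d\N(t)\ .
\end{equation}
By \eqref{fbounds} with $p=4$, $I(\eps)\ll\eps^{-2(d-1)-4\sigma(4)-\eta}=\eps^{-m-\eta}$. This proves the upper bound in Theorem \ref{order}.

\section{Totally geodesic hypersurfaces}

\subsection{Periods}

For $\xi\in\R^{1,d}$ put $\Theta(\xi)=(1+i\xi_0)^2+|\xi'|^2$. Then
\[|\Theta(\xi)|=\big|\,|\xi'|-\xi_0+i\,\big|\cdot\big|\,|\xi'|+\xi_0-i\,\big|\geq\max(1,|\xi|)\ .\]
For $n\geq5$ it follows that $J_n=\int_{\R^n}|\Theta|^{-2(d-1)}d\xi$ is finite, and that the part $|\xi|>\Lambda$ of this integral is $O(\Lambda^{-1})$.

\begin{proposition}\label{period}
Uniformly for all hypersurfaces $Z$ and for $|\xi|\leq\eps^{9/10}$,
\[\big|\langle f_\eps(\,\cdot\,\exp\xi^\sharp)\rangle_Z\big|=|A_Z(\varphi)|\ |\Theta(\xi/\eps)|^{\frac{1-d}2}\big(1+O(\eps^{1/2})\big)\ .\]
\end{proposition}

\begin{proof}
The mean $\langle\varphi(\cdot\,g)\rangle_Z$ is an $H$-invariant eigenfunction on $\mathbb H^n$. It is therefore a function $F(w)$ of $w=[ge_0,e_1]$, and
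\[(1+w^2)F''+(d+1)wF'+(\rho^2-\lambda^2)F=0\ .\]
With $a=\frac{\rho+\lambda}2$ and $b=\frac{\rho-\lambda}2$, the solution is
\[F(w)=\langle\varphi\rangle_Z\ {}_2F_1(a,b;\tfrac12;-w^2)+\langle\partial_\perp\varphi\rangle_Z\ w\,{}_2F_1(a+\tfrac12,b+\tfrac12;\tfrac32;-w^2)\ .\]
It is holomorphic off the two half-lines $\pm i[1,\infty)$. The denominators in \eqref{AZ} are positive and $\varphi$ is real, so $|A_Z(\varphi)|\asymp|\langle\varphi\rangle_Z|+|\langle\partial_\perp\varphi\rangle_Z|$. The behaviour of ${}_2F_1$ at $1$ then gives, as $w\to i$,
\[F(w)=A_Z(\varphi)\,(1+w^2)^{\frac{1-d}2}\big(1+O(|1+w^2|^{1/2})\big)\ .\]

Let $g=\exp\xi^\sharp$, $\alpha=[ge_0,e_1]$ and $\beta=[ge_1,e_1]$. Then $\langle\varphi(\cdot\,ga_s)\rangle_Z=F(\alpha\cosh s+\beta\sinh s)$. Since $g^{-1}e_1$ is a unit vector, $\beta^2-\alpha^2\leq1$. So the argument of $F$ avoids the two half-lines for $s\in i[0,\frac\pi2)$, and
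\[\langle\nu(v_\eps)(\cdot\,g)\rangle_Z=F(w)\ ,\qquad w=\alpha\sin\eps+i\beta\cos\eps\ .\]
Now $\alpha=\xi_0+O(|\xi|^3)$ and $\beta=1-\frac12[\xi,\xi]+O(|\xi|^4)$. Therefore
\[1+w^2=\eps^2\,\Theta(\xi/\eps)+O\big((\eps+|\xi|)^4\big)\ ,\]
and the result follows because $|\Theta|\geq1$.
\end{proof}

\subsection{Separation and the singular series}

Separation estimates of the following type appear in \cite{emv,mo}. Here a direct count is enough.

\begin{lemma}\label{sep}
There is $c>0$ such that, for every $V\geq1$, the map $(z,\xi)\mapsto z\exp\xi^\sharp$ is injective on the disjoint union of the sets $Z\times\{|\xi|<cV^{-2}\}$ with $|Z|\leq V$. Consequently $\sum_{|Z|\leq V}|Z|\ll V^{2n}$.
\end{lemma}

\begin{proof}
Suppose that $z\exp\xi^\sharp=z'\exp\tilde\xi^\sharp$, with $z=\Gamma g\in Z$, $z'\in Z'$ and $|\xi|,|\tilde\xi|<\delta$, where $\delta$ is small. We may take $g$ in a fixed compact set. Put $y=ge_1$ and $y'=g\exp(\xi^\sharp)\exp(-\tilde\xi^\sharp)e_1$. If $y=y'$, then $\xi=\tilde\xi$ and $z=z'$. Otherwise the component $y^\circ$ of $y'$ orthogonal to $y$ is nonzero, and $|y^\circ|\ll\delta$.

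For any $x\in\mathbb H^n$, the number of $y''\in\Gamma y'$ with $|[x,y'']|\leq1$ is $O(|Z'|)$, since each of them gives a sheet of $Z'$ passing at bounded distance from $x$. Integrate this count over $x\in\Gamma_y\backslash\Pi_y$ and unfold. This gives
\[\mathrm{vol}\big((\Gamma_y\cap\Gamma_{y'})\backslash\Omega\big)\ll|Z|\,|Z'|\ ,\qquad\Omega=\{x\in\Pi_y:\ |[x,y^\circ]|\leq1\}\ .\]
The group $\Gamma_y\cap\Gamma_{y'}$ fixes $y^\circ$. If $y^\circ$ is not spacelike, this group is trivial, and $\Omega$ contains a ball of radius $\log(1/\delta)-O(1)$. If $y^\circ$ is spacelike, $\Omega$ contains the neighbourhood of radius $\log(1/\delta)-O(1)$ of the wall $\Pi_y\cap(y^\circ)^\perp$. A ball of fixed radius in the wall injects into the quotient, and so does the part of this neighbourhood lying over it. In both cases the volume is $\gg\delta^{1-d}$. Hence $\delta\gg V^{-2}$. The last assertion follows by comparing the volume of the tubes with that of $X$.
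\end{proof}

\begin{proposition}\label{series}
For every compact $M$,
\[\sum_{|Z|\leq V}|Z|\,|A_Z(\varphi)|^{p_c}\ll V^\eta\ .\]
Hence $A_Z(\varphi)\ll|Z|^{-1/p_c+\eta}$. For $n\geq5$ the series $\mathfrak S$ converges, and its terms with $|Z|>V$ have sum $O(V^{-\delta})$ for some $\delta>0$.
\end{proposition}

\begin{proof}
Take $\eps=cV^{-2}$. By Lemma \ref{sep}, H\"older's inequality on each $Z$ and Proposition \ref{period},
\[\eps^n\sum_{|Z|\leq V}|Z|\,|A_Z(\varphi)|^{p_c}\ll\|f_\eps\|_{p_c}^{p_c}\ll\eps^{n-\eta}\ .\]
For $n\geq5$ we have $p_c<4$. So the sum of $|Z||A_Z(\varphi)|^4$ over $V<|Z|\leq2V$ is $O(V^{1-4/p_c+\eta})$. The same holds for $\varphi'$, and the Cauchy--Schwarz inequality concludes.
\end{proof}

\subsection{Lower bounds}

Assume that $A_Z(\varphi)\neq0$. Integration over $\T(Z,\eps)$ and Proposition \ref{period} give
\begin{equation}\label{low}
\|f_\eps\|_p^p\gg_Z\eps^n\ .
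\end{equation}
By \eqref{dyad} and Lemma \ref{class}, $\|\eps^{d-1}v_\eps\|_{H^{s-\Re\lambda}}\ll\eps^{\frac{d-1}2-s}$ for $s\geq0$. So the inequality of Theorem \ref{Lp} requires $s\geq\frac{d-1}2-\frac np$. This completes the proof of that theorem.

Now let $\varphi'=\varphi$. By \eqref{low} with $p=4$, $I(\eps)\gg\eps^{8-3n}$. For $n\geq5$ this is already incompatible with $\N(T)\ll T^{2n-4}$, by \eqref{sandwich}. This argument makes no use of decoupling.

Without any assumption on hypersurfaces, $I(\eps)\gg\|\nu(v_\eps)\|_2^4$, and
\[\|\nu(v_\eps)\|_2^2=\|\varphi\|_2^2\ {}_2F_1(\rho+\lambda,\rho-\lambda;\rho+\tfrac12;\cos^2\eps)\asymp\eps^{1-d}\ .\]
So $I(\eps)\gg\eps^{-m}$ under either hypothesis of Theorem \ref{order}.

Fix a small $\tau>0$. Since $\N(T)\ll T^{m+\eta}$ and $m>d-1$, the ranges $t\leq\eps^{-1+\tau}$ and $t\geq\eps^{-1-\tau}$ contribute $o(\eps^{-m})$ to the right side of \eqref{sandwich}. In the remaining range $\Psi(2\eps t)\ll\eps^{-\tau(d-1)}$. Hence $\N(\eps^{-1-\tau})\gg\eps^{-m+\tau(d-1)}$. As $\tau$ is arbitrary, Theorem \ref{order} is proved.\qed

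\section{The asymptotic formula}

In this section $n\geq5$, so that $d\geq4$ and $m=3n-8$. The manifold $M$ is as in case $i)$ or case $ii)$ of Theorem \ref{asym}. The letter $C$ denotes constants depending only on $\Gamma$.

\subsection{Away from the hypersurfaces}

\begin{proposition}\label{minor}
There is $C$ with the following property. Let $v\in\C(L)$ be $K_H$-invariant, let $R$ be large with $R\leq L^{1/C}$, and let $x\in X$. Then either $x\in\T(Z,R^C/L)$ for some $Z$ with $|Z|\leq R^C$, or
\begin{equation}\label{weyl}
|\nu(v)(x)|\ll L^\eta R^{-2/p_c}\ .
\end{equation}
\end{proposition}

\begin{proof}
{\bf Step 1.} Thickening.

Put $L'=L/R$. By Lemma \ref{class}, $\nu(v)(x)=\int_{K_H}\nu(u)(xkb_R)\,dk$ with $u\in\C(L')$. Let $\mathcal B$ be the set of products $h\exp\xi^\sharp$, with $h$ in a small fixed ball of $H$ and $|\xi|<1/L'$. Its volume is $\asymp L'^{-n}$. Apply Sobolev's inequality in the coordinates $(h,L'\xi)$, and use Lemma \ref{class} $i)$. This gives finitely many $u_i\in\C(L')$ such that
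\[|\nu(u)(x')|\ll\sum_i\frac1{\mathrm{vol}\,\mathcal B}\int_{\mathcal B}|\nu(u_i)(x'g')|\,dg'\qquad(x'\in X)\ .\]
Let $\varpi$ be the probability density on $X$ of the point $xkb_Rg'$, for $k\in K_H$ and $g'\in\mathcal B$ uniformly distributed. Since $\|\varpi\|_1=1$ and $\frac{d-1}2=\frac n{p_c}$, H\"older's inequality and Lemma \ref{class} $ii)$ give
\[|\nu(v)(x)|\ll\sum_i\|\nu(u_i)\|_{p_c}\|\varpi\|_2^{2/p_c}\ll L^\eta\big(L'^{-n}\|\varpi\|_2^2\big)^{1/p_c}\ .\]
So \eqref{weyl} holds if $L'^{-n}\|\varpi\|_2^2\ll R^{-2}$.

{\bf Step 2.} Counting returns.

Write $x=\Gamma g$ with $g$ in a fixed compact set, and put $y=ge_1$. By unfolding, $L'^{-n}\|\varpi\|_2^2$ is at most a constant times the sum, over $\gamma\in\Gamma$, of the measure of the set of pairs $(k,k')$ with
\begin{equation}\label{return}
g^{-1}\gamma g\,k'b_R\in k\,b_R\,\mathcal B\mathcal B^{-1}\ .
\end{equation}
Let $\Gamma(x)$ be the set of $\gamma$ for which such a pair exists, and let $t(\gamma)$ be the distance from $ge_0$ to $\gamma ge_0$. For $\gamma\in\Gamma(x)$,
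\begin{equation}\label{almost}
t(\gamma)\leq2\log R+O(1)\ ,\qquad\|\gamma\|\ll R^2\ ,\qquad|\gamma y-y|\ll R^2/L\ .
\end{equation}

For given $k'$, condition \eqref{return} places $kb_Re_0$ at bounded distance from a given point. This confines $k$ to a set of measure $O(R^{1-d})$. It also forces $k'b_Re_0$ to be within $\log R+O(1)$ of $g^{-1}\gamma^{-1}ge_0$. By the hyperbolic law of cosines, these two points then subtend an angle $O(e^{-t(\gamma)/2})$ at $e_0$. This confines $k'$ to a set of measure $O(e^{-(d-1)t(\gamma)/2})$. Hence
\begin{equation}\label{count}
L'^{-n}\|\varpi\|_2^2\ll R^{1-d}\sum_{\gamma\in\Gamma(x)}e^{-(d-1)t(\gamma)/2}\ .
\end{equation}

Let $\Gamma'$ be the group generated by $\Gamma(x)$. Suppose that it preserves a totally geodesic subspace of dimension at most $d-1$. The projection of $ge_0$ on this subspace is moved by at most $t(\gamma)$, and its $\Gamma'$-orbit is uniformly separated. So there are $O(e^{(d-2)t})$ elements of $\Gamma'$ with $t(\gamma)\leq t$. The sum in \eqref{count} is then $O(R^{d-3})$, and \eqref{weyl} follows. From now on we assume that $\Gamma'$ preserves no such subspace.

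{\bf Step 3.} Closing.

Let $U\subset\R^{1,n}$ be the subspace fixed by $\Gamma'$. It is positive definite, and $\dim U\leq1$ by our assumption. It is the kernel of a matrix $\mathcal M$ obtained by stacking at most $n+1$ matrices $\gamma-1$ with $\gamma\in\Gamma(x)$.

In a suitable basis the entries of $\Gamma$ lie in a number field, by local rigidity \cite{w}. As $\Gamma$ is cocompact, an element of $\Gamma(x)$ is a word of length $O(\log R)$ in fixed generators. So the minors of $\mathcal M$ have denominators and Galois conjugates bounded by $R^C$, and every nonzero minor has modulus at least $R^{-C}$. By Cramer's rule and \eqref{almost}, $y$ is within $R^C/L$ of $U$. If $L$ exceeds a suitable power of $R$, it follows that $U=\R y_0$, with $[y_0,y_0]=1$ and $|y-y_0|\leq R^C/L$.

The group $\Gamma'$ preserves no proper totally geodesic subspace of $\Pi_{y_0}$. In particular it fixes no point at infinity, for otherwise it would be cyclic and preserve a geodesic. So it is Zariski dense in the stabilizer of $y_0$ \cite{cg}. Since $\Gamma$ is arithmetic, the theorem of Borel and Harish-Chandra shows that $\Gamma_{y_0}$ is a lattice in this stabilizer. Thus $y_0$ defines a hypersurface $Z$, and $x\in\T(Z,R^C/L)$. In case $ii)$ this cannot occur.

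In case $i)$ it remains to bound $|Z|$. The line $U$ contains a nonzero vector $y_1\in\mathcal O_\Bbbk^{n+1}$ whose coordinates are, up to sign, minors of $\mathcal M$. Its norm lies between $R^{-C}$ and $R^C$. At the other places of $\Bbbk$ the group $\Gamma$ is bounded, so the conjugates of all vectors of $\Gamma y_1$ at these places are $O(R^C)$. By integrality, the points of $\Gamma y_1$, and hence those of $\Gamma y_0$, are $R^{-C}$-separated. So at most $R^C$ of the hyperplanes $\Pi_{\gamma y_0}$ meet a fixed compact fundamental domain, and $|Z|\leq R^C$.
\end{proof}

\subsection{Near the hypersurfaces}

Assume that we are in case $i)$. If $\Gamma_y$ is cocompact on $\Pi_y$, its fixed line $\R y$ is defined over $\Bbbk$, and $\Gamma_y$ is a congruence subgroup for the form $q|_{y^\perp}$. By Burger and Sarnak \cite{bs}, the first nonzero Laplace eigenvalue of every hypersurface is then at least $(2d-3)/4$. The nonspherical irreducible unitary representations of $SO_0(1,d)$, $d\geq3$, have a uniform rate of decay. Hence (see \cite[\S6]{emv}) there are $\kappa_0>0$ and $l\in\mathbb N$, independent of $Z$, such that
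\begin{equation}\label{mix}
\big|\langle F_1(\cdot\,h)\overline{F_2}\rangle_Z-\langle F_1\rangle_Z\langle\overline{F_2}\rangle_Z\big|\ll e^{-\kappa_0\,\mathrm{dist}(e_0,he_0)}\,\|F_1\|_{\C^l}\|F_2\|_{\C^l}
\end{equation}
for $h\in H$ and $F_1,F_2\in\C^\infty(X)$.

\begin{proposition}\label{major}
There are $C$ and $\kappa_1>0$ such that, for every $Z$, for $1\leq\Lambda\leq1/\eps$ and for $|\xi|\leq\Lambda\eps$, the function $z\mapsto f_\eps(z\exp\xi^\sharp)$ has standard deviation $O(\Lambda^C\eps^{\kappa_1})$ on $Z$.
\end{proposition}

\begin{proof}
Consider a term $v=v_{\eps,L}$ of \eqref{dyad}. By Lemma \ref{class} with $R=L$,
\[\nu(v)(z\exp\xi^\sharp)=\int_{K_H}F_k(zkb_L)\,dk\ ,\qquad F_k=\nu\big(\pi(\exp\xi_k^\sharp)u\big)\ ,\quad\xi_k=b_L^{-1}k^{-1}\xi\ ,\]
where $u$ stays in a bounded subset of $\C^\infty(S)$. We have $|\xi_k|\ll\Lambda$, and $[\xi_k,\xi_k]=[\xi,\xi]$ is bounded. Since $(\xi_k^\sharp)^3=-[\xi_k,\xi_k]\,\xi_k^\sharp$, it follows that $\|\exp\xi_k^\sharp\|\ll\Lambda^2$. So $\|F_k\|_{\C^l}\ll\Lambda^C$. By \eqref{mix}, the variance on $Z$ is
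\[\ll\Lambda^C\iint e^{-\kappa_0\,\mathrm{dist}(kb_Le_0,\,k'b_Le_0)}dk\,dk'\ .\]
The distance is at least $\log L$ outside a set of pairs of measure $O(L^{-(d-1)/2})$. So the standard deviation is $O(\Lambda^CL^{-\kappa_1})$ for some $0<\kappa_1<1$. Summing over $L$ with the weights $(L\eps)^{d-1}$ gives the result.
\end{proof}

\subsection{End of the proof}

\begin{proposition}\label{Iasym}
For some $\delta>0$,
\[I(\eps)=\mu_nJ_n\,\mathfrak S\,\eps^{-m}+O(\eps^{-m+\delta})\ .\]
\end{proposition}

\begin{proof}
Fix a small $\tau>0$. Put $R=\eps^{-\tau}$ and $\Lambda=R^{C+1}$, with $C$ as in Proposition \ref{minor}. Let $\mathfrak M$ be the union of the tubes $\T(Z,\Lambda\eps)$ with $|Z|\leq\Lambda$. It is empty in case $ii)$.

In \eqref{dyad}, the terms with $L\leq1/(\eps R)$ contribute $O(R^{1-d})$ to $f_\eps$. Apply Proposition \ref{minor} to the other terms. Outside $\mathfrak M$ we get $|f_\eps|+|f_\eps'|\ll R^{-1/p_c}$. Since $p_c<4$, \eqref{fbounds} yields
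\[\int_{X\setminus\mathfrak M}|f_\eps f'_\eps|^2\ll R^{-(4-p_c)/p_c}\int_X\big(|f_\eps|+|f'_\eps|\big)^{p_c}\ll\eps^{n+\delta}\ .\]

If $\tau$ is small enough, Lemma \ref{sep} shows that the tubes forming $\mathfrak M$ are embedded and disjoint, with total volume $O(\Lambda^{3n}\eps^n)$. The functions $f_\eps,f'_\eps$ are bounded. By Proposition \ref{major}, we may replace them on each slice $Z\exp\xi^\sharp$ by their mean values, with a total error $O(\Lambda^C\eps^{n+\kappa_1})$. For $\tau$ small this is $O(\eps^{n+\delta})$. Proposition \ref{period} now gives
\[\int_{\mathfrak M}|f_\eps f'_\eps|^2=\mu_n\,\eps^n\sum_{|Z|\leq\Lambda}|Z|\,|A_Z(\varphi)A_Z(\varphi')|^2\int_{|\xi|<\Lambda}|\Theta|^{-2(d-1)}d\xi+O(\eps^{n+\delta})\ .\]
Completing the integral, and completing the sum by Proposition \ref{series}, costs a negative power of $\Lambda$. Finally, $n-4(d-1)=-m$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{asym}]
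The convergence of $\mathfrak S$ is part of Proposition \ref{series}. In case $ii)$ we have $\mathfrak S=0$, and the result follows from Proposition \ref{Iasym} and \eqref{sandwich}.

In case $i)$, the same two statements give $\N(T)\ll T^m$. So the increasing functions $x\mapsto T^{-m}\N(Tx)$ are uniformly $O(x^m)$. Let $\N_*$ be a limit of these functions along a sequence $T\to\infty$. Apply \eqref{spec} and Proposition \ref{Iasym} with $2\eps=y/T$. Since $m>d-1$, the upper bound for $\omega_t$ in 3.2 makes the contributions of very small and very large $t_j/T$ uniformly small. The asymptotic formula for $\omega_t$ then gives
\[\int_0^\infty\Psi(xy)\,d\N_*(x)=2^m\mu_nJ_n\,\mathfrak S\,y^{-m}\qquad(y>0)\ .\]
The Mellin transform of $\Psi$ is
\[\widetilde\Psi(s)=\frac{\Gamma(s)\,B(\frac{s+1}2-\rho,\rho)}{2\,B(\frac12,\rho)}\qquad(\Re s>d-1)\ .\]
It has no zero on the line $\Re s=m$. After an integration by parts, the preceding identity says that the bounded function $x^{-m}\N_*(x)$ has constant multiplicative convolution with an integrable kernel whose Fourier transform does not vanish. By Wiener's theorem this function is constant. Thus
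\[\N_*(x)=C_n\mathfrak S\,x^m\ ,\qquad C_n=\frac{2^m\mu_nJ_n}{m\,\widetilde\Psi(m)}>0\ .\]
All limits coincide, and the theorem follows.
\end{proof}

\subsection{Final remarks}

Proposition \ref{series} contains the bound $\langle\varphi\rangle_Z\ll|Z|^{-\frac{n-2}{2n}+\eta}$ for every compact $M$. This is a rate for the equidistribution of hypersurfaces \cite{ms}, obtained with no spectral gap assumption. For congruence manifolds, a polynomial rate was already known \cite{emv}.

We have not proved the asymptotic formula for all compact $M$. Two points of the proof use arithmetic: the end of Step 3 in Proposition \ref{minor}, and the uniform estimate \eqref{mix}. In a nonarithmetic lattice, the stabilizer of a hyperplane may be Zariski dense in $SO_0(1,d)$ without being a lattice, and the contribution of such hyperplanes would have to be controlled. For $n=3$ and $n=4$, Theorem \ref{order} determines the exponent, but our method does not remove the factor $T^{\eta}$.

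\end{document}
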